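\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Prob}[1]{\mathbf{Pr}\left[#1\right]}
\newcommand{\E}[1]{\mathbf{E}\left[#1\right]}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cube}{\{0,1\}^V}

\title{The Satisfiability Threshold of Random Quantum $k$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the satisfiability threshold of random quantum $k$-SAT asymptotically in $k$. For $\alpha n$ random rank-one projectors on $n$ qubits, each acting on $k$ of them, the transition takes place at $\alpha=(1+o_k(1))\,2^k/(ek^2)$. Earlier work placed it between $2^k/(12ek^2)$ and about $0.573\cdot 2^k$. The proof also shows that the quantum Lov\'asz local lemma is asymptotically tight for qubits, even on linear hypergraphs. The largest degree that guarantees satisfiability is $(1+o_k(1))\,2^k/(ek)$, which is half of the corresponding value for classical $k$-SAT.
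\end{abstract}

\maketitle

\section{Introduction}

Quantum $k$-SAT, introduced by Bravyi \cite{Bra06}, extends the satisfiability of CNF formulas from bits to qubits. Let $\Phi=(V,\mathcal C)$ be a $k$-uniform hypergraph on $n$ vertices. Put a qubit on each vertex and a rank-one projector on the $k$ qubits of each hyperedge. A \emph{solution} is a vector annihilated by all the projectors. If every projector is $|1\cdots1\rangle\langle1\cdots1|$, the solutions are spanned by the independent sets of $\Phi$. Other basis vectors give arbitrary $k$-CNF formulas.

Let $Z(\Phi)$ be the least dimension of the solution space over all choices of projectors, and call $\Phi$ \emph{satisfiable} if $Z(\Phi)>0$. Independent Haar-random projectors attain this minimum with probability one \cite{LMSS10}. \emph{Random quantum $k$-SAT} is therefore a question about the hypergraph $\Phi(k,n,\alpha)$ formed by $\lfloor\alpha n\rfloor$ independent uniform $k$-subsets of $V$: for which densities $\alpha$ is it satisfiable?

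Laumann, Moessner, Scardicchio and Sondhi \cite{LMSS10} posed this question and answered it for $k=2$. Bravyi, Moore and Russell \cite{BMR10} proved unsatisfiability above about $0.573\cdot2^k$ for large $k$, and above $3.594$ for $k=3$. In the other direction, Ambainis, Kempe and Sattath \cite{AKS12} proved a quantum Lov\'asz local lemma, by which every hypergraph of maximum degree at most $2^k/(ek)$ is satisfiable. They deduced that $\Phi(k,n,\alpha)$ is satisfiable for $\alpha\le 2^k/(12ek^2)$. Sattath, Morampudi, Laumann and Moessner \cite{SMLM16} strengthened the lemma to Shearer's criterion and conjectured that this criterion is tight. He, Li, Sun and Zhang \cite{HLSZ19} proved tightness when the qubits may be replaced by systems of sufficiently large dimension. For qubits, to our knowledge, the gap of order $k^2$ in the random model has remained.

We close this gap and identify the leading constant. Write
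\[
 \alpha^*:=\frac{2^k}{ek^2},\qquad d^*:=k\alpha^*=\frac{2^k}{ek}.
\]

\begin{theorem}\label{thm:random}
For every $\eps\in(0,1)$ there is $k_0$ such that, for every fixed $k\ge k_0$ and $\alpha>0$, the following hold with probability tending to one as $n\to\infty$.
\begin{enumerate}
\item If $\alpha\le(1-\eps)\alpha^*$, then $Z(\Phi(k,n,\alpha))\ge 2^n e^{-3n/k^2}$.
\item If $\alpha\ge(1+\eps)\alpha^*$, then $Z(\Phi(k,n,\alpha))=0$.
\end{enumerate}
\end{theorem}

Thus the solution space keeps almost one bit of entropy per qubit up to the transition. Part (1) refines the argument of \cite{AKS12}. The main work is in part (2).

Since $Z$ is a minimum, we may choose the projectors. We let most of them converge to the clauses of a random CNF formula. The limiting solutions obey more than these clauses: they vanish on every assignment that has a certain \emph{witness tree}. Witness trees are produced by a percolation process that follows the iteration $\eta\mapsto ae^{\eta}$, where $a=\alpha k^2/2^k$. This iteration diverges exactly when $a>1/e$. Some assignments escape the percolation, but we show that they are sparse in almost every subcube of dimension $k^{-3/4}n$. An entropy inequality then shows that $o_k(\alpha^*)\,n$ further projectors remove all of them.

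The failure probability in this argument is small enough that we can also bound the degrees and forbid short cycles. A hypergraph is \emph{linear} if any two of its hyperedges have at most one common vertex.

\begin{theorem}\label{thm:degree}
For every $\eps\in(0,1)$ there is $k_0$ such that, for every $k\ge k_0$, there is an unsatisfiable $k$-uniform hypergraph of maximum degree at most
\[
 (1+\eps)\cdot\frac{2^k}{ek}.
\]
It can be taken to be linear, and indeed to have arbitrarily large girth.
\end{theorem}

So the degree bound in the quantum local lemma is asymptotically best possible.

Our $k_0$ is very large. The entropy step on its own, however, improves the bounds of \cite{BMR10} for small $k$ too. For $k=3$ it gives $7/3$.

\begin{theorem}\label{thm:allk}
For every $k\ge2$ and every $\alpha>(2^k-1)/k$, the hypergraph $\Phi(k,n,\alpha)$ is unsatisfiable with probability tending to one as $n\to\infty$.
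\end{theorem}

\subsection*{Relation to hypergraph independent sets and classical CNF formulas}

Qiu, Wang and Zhang \cite{QWZ22}, following Hermon, Sly and Zhang \cite{HSZ19}, sample hypergraph independent sets under a condition of local lemma type by showing that a percolation of witnesses dies out. Their work belongs to a line of research that asks how close such conditions are to the true thresholds. For counting and sampling the solutions of classical instances, the answer is now known up to constants \cite{LWYZZ26,JMP26}. We address the existence of solutions in the quantum case, and we use a percolation of witnesses in its supercritical phase.

The classical existence thresholds differ from ours. Gebauer, Szab\'o and Tardos \cite{GST16} showed that the largest degree that guarantees satisfiability of a $k$-CNF formula is $(2+o_k(1))\,d^*$. For large $k$, every CNF formula on the hypergraphs of Theorem~\ref{thm:degree} is therefore satisfiable. Classical random $k$-SAT is satisfiable up to density $2^k\ln2-O(k)$ \cite{AP04}, which exceeds $\alpha^*$ by a factor of order $k^2$.

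\section{Preliminaries}

\subsection{Quantum satisfiability and random formulas}

We use the following notation.
\begin{itemize}
\item The vertex set is $V=[n]$, and hyperedges may be repeated. The \emph{girth} of a hypergraph is the length of a shortest cycle in its bipartite vertex--hyperedge incidence graph. Girth greater than $4$ means linear.

\item For $u\in(\mathbb C^2)^{\otimes V}$ and an \emph{assignment} $\sigma\in\cube$, we write $u(\sigma)$ for the coordinate of $u$ at $\sigma$. The vector $u$ is \emph{supported on} $\Omega\subseteq\cube$ if $u(\sigma)=0$ for all $\sigma\notin\Omega$.

\item A \emph{constraint} on a hyperedge $C$ is a linear form $f$ on $(\mathbb C^2)^{\otimes C}$. We write $fu:=(f\otimes\mathrm{Id})u$ for the contraction, and $u$ satisfies the constraint if $fu=0$. For $f=\langle\psi|$, this says that $|\psi\rangle\langle\psi|$ annihilates $u$. Contractions on disjoint sets of qubits commute.

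\item $Z(\Omega;\Phi)$ is the minimum, over all choices of constraints on the hyperedges of $\Phi$, of the dimension of the space of solutions supported on $\Omega$. Thus $Z(\Phi)=Z(\cube;\Phi)$, and $Z(\Omega;\Phi)=|\Omega|$ if $\Phi$ has no hyperedges. Adding hyperedges cannot increase $Z$.
\end{itemize}
The solution space is the kernel of a matrix whose entries are linear in the coefficients of the constraints. Its dimension is minimal outside the zero set of a nonzero polynomial in these coefficients. This is why Haar-random projectors attain $Z(\Phi)$.

A \emph{clause} is a hyperedge $C$ with a forbidden pattern $\xi_C\in\{0,1\}^C$, and a \emph{formula} is a multiset of clauses. We use the same symbol for a formula and its hypergraph. The \emph{true set} of a clause under $\sigma$ is
\[
 A_C(\sigma):=\{v\in C:\sigma(v)\ne\xi_C(v)\}.
\]
In the \emph{Poisson formula of density $\alpha$}, each of the $2^k\binom nk$ possible clauses appears an independent Poisson number of times, with mean $\alpha n/(2^k\binom nk)$. Equivalently, the formula consists of a Poisson number, with mean $\alpha n$, of independent uniform clauses.

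\subsection{The local lemma, correlation and entropy}

We need the following form of the quantum local lemma.

\begin{lemma}[\cite{AKS12}]\label{lem:qlll}
Suppose that $m$ constraints act on $N$ qubits, each constraint on $k$ of them, and that each qubit is in at most $d^*$ constraints. Then the solution space has dimension at least $2^N(1-e2^{-k})^m$.
\end{lemma}

This is a special case of the general statement in \cite{AKS12}. Write $i\sim j$ if two distinct constraints share a qubit. If $y_i\in[0,1)$ and constraint $i$ excludes at most a fraction $y_i\prod_{j\sim i}(1-y_j)$ of the total dimension, then the solutions occupy at least a fraction $\prod_i(1-y_i)$. Take every $y_i$ equal to $y=e2^{-k}$. Each constraint has at most $1/y-1$ neighbours, and $y(1-y)^{1/y-1}\ge2^{-k}$.

Harris's inequality \cite{Har60} states that decreasing events, determined by independent random variables, are positively correlated. We apply it to the clause multiplicities of the Poisson formula.

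\begin{lemma}\label{lem:girth}
For fixed $k\ge3$, $\alpha$ and $g$, the probability that the Poisson formula of density $\alpha$ has girth greater than $g$ is bounded away from zero as $n\to\infty$.
\end{lemma}

\begin{proof}
If the girth is at most $g$, then some clause is repeated, or some $l$ distinct clauses with $2\le l\le g/2$ are present and form a cycle. Each of these events is increasing, and for large $n$ has probability at most $1/2$. The events of the first kind have total probability $O(n^{2-k})$. The expected number of clauses containing two given vertices is at most $\alpha k^2/n$, so those of the second kind have total probability at most $\sum_{l\le g/2}(\alpha k^2)^l$. Now apply Harris's inequality and the bound $1-x\ge e^{-2x}$ for $x\in[0,1/2]$.
\end{proof}

Let $\Omega\subseteq\cube$ be nonempty and let $S\subseteq V$. The \emph{$S$-fibers} of $\Omega$ are the classes of elements of $\Omega$ that agree outside $S$. Write $F_S(\sigma)$ for the fiber containing $\sigma$, and set
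\[
 h_t(\Omega):=\E{\ln|F_S(\sigma)|},
\]
where $S$ is a uniform $t$-subset of $V$ and $\sigma$ is an independent uniform element of $\Omega$. The monotonicity in the next lemma is Han's inequality \cite{Han78}.

\begin{lemma}\label{lem:han}
The ratio $h_t(\Omega)/t$ is nondecreasing for $1\le t\le n$, and $h_n(\Omega)=\ln|\Omega|$. For a uniform $k$-set $S$, the expected number of $S$-fibers is at least $e^{-h_k(\Omega)}|\Omega|$.
\end{lemma}

\begin{proof}
The quantity $h_t$ is the average over $S$ of the conditional entropy $H(\sigma_S\mid\sigma_{V\setminus S})$. Let $c_j$ be the average of $H(\sigma(v_j)\mid\sigma(v_{j+1}),\dots,\sigma(v_n))$ over all orderings $v_1,\dots,v_n$ of $V$. The chain rule gives $h_t=c_1+\dots+c_t$. Conditioning reduces entropy, so $c_j$ is nondecreasing, and hence so is $h_t/t$. Finally, the expected number of fibers equals $|\Omega|\cdot\E{1/|F_S(\sigma)|}$, and Jensen's inequality applies.
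\end{proof}

\section{Unsatisfiability via Degeneration}

In this section we bound $Z(\Phi)$ by the size of a set of assignments. The tool is the following version of a standard semicontinuity argument, familiar from the passage to initial ideals in commutative algebra.

\begin{lemma}\label{lem:limit}
Let $\Omega,\Omega'\subseteq\cube$. For each small $z>0$, fix constraints on a hypergraph $\Phi_1$, and let $K_z$ be the space of their solutions supported on $\Omega$. Suppose that every limit of unit vectors $u_j\in K_{z_j}$ with $z_j\to0$ is supported on $\Omega'$. Then for every hypergraph $\Phi_2$ on $V$,
\[
 Z(\Omega;\Phi_1\cup\Phi_2)\le Z(\Omega';\Phi_2).
\]
\end{lemma}

\begin{proof}
Fix constraints on $\Phi_2$ that attain $Z(\Omega';\Phi_2)$, and let $D=Z(\Omega;\Phi_1\cup\Phi_2)$. Since $D$ is a minimum, each $K_z$ contains $D$ orthonormal vectors that satisfy these constraints. By compactness, such families converge along some sequence $z_j\to0$. The limit consists of $D$ orthonormal vectors that are supported on $\Omega'$ and satisfy the constraints on $\Phi_2$.
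\end{proof}

We apply the lemma to two families of constraints.

\subsection{Witness trees}

Fix a formula $\Phi_1$. A nonempty set $\T$ of its clauses is a \emph{clause tree} if its incidence graph is a tree and no vertex lies in more than two clauses of $\T$. A vertex $v$ that lies in exactly one clause of $\T$ is a \emph{leaf}, and $C(v)$ denotes that clause.

\begin{definition}
A clause tree is a \emph{witness tree} for $\sigma$ if $\sigma(v)=\xi_{C(v)}(v)$ for every leaf $v$.
\end{definition}

A violated clause is a witness tree by itself. The definition places no condition on the shared vertices, so a satisfying assignment can have a witness tree as well.

\begin{lemma}\label{lem:witness}
If every assignment outside $\Omega$ has a witness tree in $\Phi_1$, then $Z(\Phi_1\cup\Phi_2)\le Z(\Omega;\Phi_2)$ for every $\Phi_2$.
\end{lemma}

\begin{proof}
Number the clauses of $\Phi_1$ by distinct positive integers $i_C$. Put on $C$ the constraint $\bigotimes_{v\in C}\ell_{C,v}$, where
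\[
 \ell_{C,v}:=\langle\xi_C(v)|+z\,i_C\,\langle1-\xi_C(v)|.
\]
If distinct clauses $C,C'$ contain $v$, the determinant of $\ell_{C,v}$ and $\ell_{C',v}$ is $\pm z(i_C-i_{C'})$ or $\pm(1-z^2i_Ci_{C'})$. These two forms are therefore linearly independent for small $z>0$.

We claim that every solution $u$ and every clause tree $\T$ satisfy
\begin{equation}\label{eq:tree}
 \Big(\bigotimes_{v\text{ leaf of }\T}\ell_{C(v),v}\Big)u=0.
\end{equation}
The proof eliminates one shared qubit at a time, as in Bravyi's algorithm for quantum $2$-SAT \cite{Bra06}. For $|\T|=1$, equation \eqref{eq:tree} is a constraint. Otherwise let $w$ lie in two clauses $C,C'$ of $\T$. Cutting $\T$ at $w$ gives two smaller clause trees. Their only common vertex is $w$, which is a leaf of both, and their other leaves are the leaves of $\T$. Let $u'$ be the left side of \eqref{eq:tree}. Contractions commute, so the induction hypothesis for the two trees gives $\ell_{C,w}u'=\ell_{C',w}u'=0$. The two forms span the dual of $\mathbb C^2$, so $u'=0$.

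Let $u$ now be a limit of solutions as $z\to0$. Since $\ell_{C,v}\to\langle\xi_C(v)|$, equation \eqref{eq:tree} shows that $u(\sigma)=0$ whenever $\T$ is a witness tree for $\sigma$. Thus $u$ is supported on $\Omega$, and Lemma~\ref{lem:limit} applies.
\end{proof}

We find witness trees by a percolation on the true sets.

\begin{definition}\label{def:refute}
The formula $\Phi_1$ \emph{refutes $\sigma$ in $R$ rounds} if there are sets $\varnothing=D_0\subseteq D_1\subseteq\dots\subseteq D_R\subseteq V$ with the following properties.
\begin{enumerate}
\item For each $i\in[R]$ and $v\in D_i\setminus D_{i-1}$, there is a clause $C_v$ with $v\in A_{C_v}(\sigma)\subseteq D_{i-1}\cup\{v\}$. We call $i$ the \emph{round} of $v$.
\item There is a clause $C_*$, different from all the $C_v$, with $A_{C_*}(\sigma)\subseteq D_R$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:refute}
If $\Phi_1$ has girth greater than $4R+2$ and refutes $\sigma$ in $R$ rounds, then $\sigma$ has a witness tree.
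\end{lemma}

\begin{proof}
The clauses $C_v$ are distinct, because $v$ is the unique vertex of largest round in $A_{C_v}(\sigma)$. Start with $\T=\{C_*\}$, and add $C_v$ to $\T$ whenever $v$ lies in the true set of a clause of $\T$. Let $Q$ be the union of the true sets of the final family, so that $|\T|=|Q|+1$.

Rounds decrease strictly along each chain of additions. Hence every node of the incidence graph of $\T$ is within distance $2R+1$ of $C_*$ in that graph. By the girth assumption, the graph is a tree. Writing $\deg_\T(v)$ for the number of clauses of $\T$ that contain $v$, we obtain
\[
 \sum_{v:\ \deg_\T(v)\ge1}(\deg_\T(v)-1)=|\T|-1=|Q|.
\]
Each $v\in Q$ has degree at least two, since it lies in $C_v$ and in the clause that caused $C_v$ to be added. So the vertices of $Q$ have degree exactly two, and all other vertices of $\T$ are leaves. No leaf lies in the true set of its clause, so $\T$ is a witness tree for $\sigma$.
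\end{proof}

\subsection{Fibers and thin sets}

The second family of constraints removes one assignment from every fiber. Order the patterns in $\{0,1\}^C$ lexicographically. Let $\Omega^C$ be obtained from $\Omega$ by deleting, from each $C$-fiber, the element whose pattern on $C$ comes first.

\begin{lemma}\label{lem:fiber}
For all $\Omega$, $C$ and $\Phi_2$, we have $Z(\Omega;\{C\}\cup\Phi_2)\le Z(\Omega^C;\Phi_2)$.
\end{lemma}

\begin{proof}
List the patterns in order as $\tau_1,\dots,\tau_{2^k}$, and use the constraint $\sum_j z^j\langle\tau_j|$. If $u$ is a solution supported on $\Omega$, then every fiber $F$ satisfies $\sum_{\sigma\in F}z^{j(\sigma)}u(\sigma)=0$, where $\tau_{j(\sigma)}$ is the pattern of $\sigma$. For a unit vector $u$ and $z<1$, the first element $\sigma$ of $F$ therefore has $|u(\sigma)|\le2^kz$. Now apply Lemma~\ref{lem:limit}.
\end{proof}

\begin{definition}
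For $\theta\in(0,1]$, a set $\Omega$ is \emph{$\theta$-thin} if every nonempty $\Omega'\subseteq\Omega$ satisfies $h_k(\Omega')\le\ln(1/\theta)$.
\end{definition}

\begin{lemma}\label{lem:collapse}
Let $\Omega_0$ be $\theta$-thin, let $C_1,\dots,C_N$ be independent uniform hyperedges, and put $\Omega_i:=\Omega_{i-1}^{C_i}$. Then
\[
 Z(\Omega_0;\{C_1,\dots,C_N\})\le|\Omega_N|
 \qquad\text{and}\qquad
 \E{|\Omega_N|}\le(1-\theta)^N|\Omega_0|.
\]
\end{lemma}

\begin{proof}
The first bound follows by iterating Lemma~\ref{lem:fiber}. By Lemma~\ref{lem:han}, given $\Omega_{i-1}$, step $i$ deletes at least $\theta|\Omega_{i-1}|$ elements in expectation. This gives the second.
\end{proof}

\subsection{The unsatisfiability criterion}

Every set is $2^{-k}$-thin. Above density $\alpha^*$, the assignments that escape refutation form a much thinner set. From now on, put
\[
 \delta:=k^{-3/4}.
\]

\begin{lemma}\label{lem:thin}
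For every $a>1/e$ and all sufficiently large $k$, there is $R=R(a,k)$ such that the following holds for large $n$. With probability at least $1-2e^{-\delta n/80}$, the assignments that the Poisson formula of density $a2^k/k^2$ does not refute in $R$ rounds form a $\theta$-thin set, where
\[
 \theta:=2^{-k}\exp(k^{1/4}/100).
\]
\end{lemma}

We prove this in Section~\ref{sec:percolation}. It has the following consequence.

\begin{proposition}\label{prop:unsat}
For every $\eps\in(0,1)$ and all sufficiently large $k$, there is $g$ such that, for large $n$, the Poisson formula $\Phi$ of density $(1+\eps)\alpha^*$ satisfies
\[
 \Prob{\Phi\text{ has girth greater than }g\text{ and }Z(\Phi)>0}\le e^{-n/k}.
\]
\end{proposition}

\begin{proof}
Write $\Phi=\Phi_1\cup\Phi_2$, with independent Poisson formulas of densities $(1+\eps/2)\alpha^*$ and $\eps\alpha^*/2$. Apply Lemma~\ref{lem:thin} to $\Phi_1$ with $a=(1+\eps/2)/e$. Let $\Omega$ be the set of unrefuted assignments, and take $g=4R+2$. If $\Phi$ has girth greater than $g$, then Lemmas~\ref{lem:witness} and~\ref{lem:refute} give $Z(\Phi)\le Z(\Omega;\Phi_2)$.

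Condition on any $\Phi_1$ for which $\Omega$ is $\theta$-thin. The number $N$ of clauses of $\Phi_2$ is Poisson, so Lemma~\ref{lem:collapse} gives
\[
 \Prob{Z(\Omega;\Phi_2)>0}\le2^n\,\E{(1-\theta)^N}
 =2^n\exp\Big(-\frac{\eps\exp(k^{1/4}/100)}{2ek^2}\,n\Big)\le e^{-n}
\]
for large $k$. The probability in the statement is thus at most $2e^{-\delta n/80}+e^{-n}\le e^{-n/k}$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:random} to \ref{thm:allk}}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Part (1) is proved in Section~\ref{sec:sat}. For part (2), let $\Phi$ be the Poisson formula of density $(1+\eps/2)\alpha^*$, and take $g$ from Proposition~\ref{prop:unsat}. Having girth greater than $g$ and being satisfiable are both decreasing events. By Harris's inequality,
\[
 \Prob{\Phi\text{ has girth greater than }g}\cdot\Prob{Z(\Phi)>0}\le e^{-n/k}.
\]
Lemma~\ref{lem:girth} now gives $\Prob{Z(\Phi)>0}=O(e^{-n/k})$. With probability tending to one, $\Phi$ has at most $\lfloor\alpha n\rfloor$ clauses, and then its hypergraph can be coupled to lie inside $\Phi(k,n,\alpha)$.
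\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Let $\Phi$ be the Poisson formula of density $(1+\eps/3)\alpha^*$. Let $g\ge4$ be any number at least as large as the one in Proposition~\ref{prop:unsat}. The degree of each vertex is Poisson with mean $(1+\eps/3)d^*$. For large $k$, it exceeds $(1+\eps)d^*$ with probability at most $1/(4k)$.

By Harris's inequality and Lemma~\ref{lem:girth}, the probability that the girth exceeds $g$ and all degrees are at most $(1+\eps)d^*$ is at least $c\,(1-1/(4k))^n$, where $c>0$ does not depend on $n$. For large $n$ this is greater than $e^{-n/k}$. By Proposition~\ref{prop:unsat}, some hypergraph with both properties is unsatisfiable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:allk}]
Run the process of Lemma~\ref{lem:collapse} from the full cube. Fix a large integer $L$ and put $\gamma=(\ln2)/L$. By Lemma~\ref{lem:han}, a set of size at most $e^{sn}$ with $s\ge0$ is $e^{-ks}$-thin. By Markov's inequality, $\lceil(\gamma+\gamma^2)e^{ks}n\rceil$ further hyperedges reduce its size to at most $e^{(s-\gamma)n}$, except with probability at most $e^{-\gamma^2n}$.

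Apply this for $s=L\gamma,(L-1)\gamma,\dots,0$. With probability tending to one, the final set has size less than one and so is empty. The number of hyperedges used is $(1+\gamma)\gamma n\sum_{j=0}^Le^{kj\gamma}+O(1)$. As $L\to\infty$, the coefficient of $n$ tends to $\int_0^{\ln2}e^{ks}\,ds=(2^k-1)/k$.
\end{proof}

\section{Percolation on Random Formulas}\label{sec:percolation}

This section proves Lemma~\ref{lem:thin}. Fix constants $1/e<b<b'<a$ with $b<1$. We take $k$ large in terms of these constants, and then $n$ large in terms of $k$. The notation $o(1)$ stands for a quantity that these two choices make arbitrarily small. Put $J:=\lceil\ln^2k\rceil$.

The percolation follows the sequence defined by $\eta_{-1}=-\infty$, $\eta_0=0$ and
\begin{equation}\label{eq:eta}
 \eta_{i+1}=\eta_i+\Delta_{i+1},\qquad
 \Delta_{i+1}:=\min\big\{1,\ b\,(e^{\eta_i}-e^{\eta_{i-1}})\big\}.
\end{equation}
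As long as the increments are below $1$, summing them gives $\eta_{i+1}=be^{\eta_i}$. Since
\[
 \min_{\eta}\,(be^\eta-\eta)=1+\ln b>0,
\]
each of these increments is at least $1+\ln b$. This is the source of the constant $1/e$.

As $be^\eta-\eta\to\infty$ for $\eta\to\infty$, the increment reaches $1$ after a number of steps depending only on $b$. It then stays at $1$, because $\Delta_{i+1}\ge\Delta_i$ implies $e^{\eta_{i+1}}-e^{\eta_i}\ge e^{\eta_i}-e^{\eta_{i-1}}$. Let $R$ be the first index with $\eta_R\ge\frac12\ln k+4$. For large $k$,
\begin{equation}\label{eq:R}
 \Delta_i\ge1+\ln b\ \text{ for all }i\ge1,\qquad \Delta_R=1,\qquad \eta_R\le\ln k.
\end{equation}

\subsection{One assignment}

Definition~\ref{def:refute} involves only the multiset of true sets. We say that a multiset of subsets of $V$ \emph{percolates} if its members can serve as the true sets in that definition, with the value of $R$ just fixed. Adding sets preserves this property. The exploration below is a round-by-round version of the collapse process for random hypergraphs studied by Darling and Norris \cite{DN05}.

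\begin{lemma}\label{lem:one}
Suppose that each $A\subseteq V$ with $1\le|A|\le J$ appears an independent Poisson number of times, with mean at least
\begin{equation}\label{eq:mean}
 \frac{b'n}{k^2}\Big(\frac kn\Big)^{|A|}.
\end{equation}
Then the resulting multiset percolates with probability at least $1-e^{-3\delta^2n}$.
\end{lemma}

\begin{proof}
We construct sets $D_i$ of size $\lfloor\eta_in/k\rfloor$. If $|D|=\lfloor\eta n/k\rfloor$ with $0\le\eta\le\ln k$, then for fixed $l$ we have $\binom{|D|}{l}(k/n)^l\to\eta^l/l!$ as $n\to\infty$. Also $\sum_{l\ge J}(\ln k)^l/l!=o(1)$. Hence
\begin{equation}\label{eq:exp}
 \sum_{B\subseteq D,\ |B|<J}(k/n)^{|B|}=e^\eta+o(1).
\end{equation}

Suppose that $D_0,\dots,D_i$ have been constructed, with $i<R$. For each $v\notin D_i$, expose the sets $B\cup\{v\}$ with $B\subseteq D_i$, $B\not\subseteq D_{i-1}$ and $|B|<J$. When $i=0$, expose only $\{v\}$. For $i\ge1$, each of these sets has at least two elements outside $D_{i-1}$, while each previously exposed set has at most one. So they are new, and different vertices $v$ expose different sets.

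Call $v$ \emph{successful} if one of its sets is present. By \eqref{eq:eta}--\eqref{eq:exp}, the total mean of the sets exposed by $v$ is at least
\[
 \frac{b'}k\big(e^{\eta_i}-e^{\eta_{i-1}}-o(1)\big)\ge(1-o(1))\,\frac{b'}{b}\cdot\frac{\Delta_{i+1}}k.
\]
There are $(1-o(1))n$ candidates, and they succeed independently. The expected number of successes is therefore at least $(1-o(1))(b'/b)\Delta_{i+1}n/k$. To form $D_{i+1}$ we need at most $\Delta_{i+1}n/k+1$ successful vertices. Since $b'>b$, the Chernoff bound shows that there are enough, except with probability at most $e^{-cn/k}$, where $c>0$ depends only on $b$ and $b'$.

Once $D_R$ is constructed, consider the sets $A\subseteq D_R$ with $|A|<J$ that have at least two elements outside $D_{R-1}$. None of them has been exposed, and any one that is present can serve as the true set of $C_*$. In the sum \eqref{eq:exp} for $D_R$, the sets with at most one element outside $D_{R-1}$ contribute at most $(1+\Delta_R)e^{\eta_{R-1}}+o(1)$. The total mean of our sets is thus at least
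\[
 \frac{b'n}{k^2}\big((1-2/e)\,e^{\eta_R}-o(1)\big)\ge(1-o(1))(e^3-2e^2)\,k^{-3/2}n\ge4\delta^2n.
\]
The construction fails with probability at most $Re^{-cn/k}+e^{-4\delta^2n}\le e^{-3\delta^2n}$.
\end{proof}

\subsection{Several assignments}

Let $\Phi_1$ be the Poisson formula of density $a2^k/k^2$, and let $\Omega$ be the set of assignments that it does not refute in $R$ rounds. A first moment bound based on Lemma~\ref{lem:one} saves only a factor $e^{-O(\delta^2n)}$ in $|\Omega|$. This is too little to deduce Lemma~\ref{lem:thin} from the size of $\Omega$. We will also use that assignments a small distance apart can be refuted by disjoint families of clauses.

\begin{lemma}\label{lem:several}
Let $r\le k$, and let $\sigma_1,\dots,\sigma_r$ have pairwise Hamming distances at least $\delta n/4$. Then
\[
 \Prob{\sigma_1,\dots,\sigma_r\in\Omega}\le e^{-3r\delta^2n}.
\]
\end{lemma}

\begin{proof}
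Call a possible clause $C$ \emph{private to $i$} if $|A_C(\sigma_i)|\le J$ and $|A_C(\sigma_{i'})|>J$ for all $i'\ne i$. No clause is private to two indices.

Fix $i$ and a set $A$ of size $j\in[J]$. A clause with $A_C(\sigma_i)=A$ is determined by its other $k-j$ vertices, so there are $\binom{n-j}{k-j}$ such clauses. Choose one uniformly. A vertex of $C\setminus A$ belongs to $A_C(\sigma_{i'})$ exactly when $\sigma_i$ and $\sigma_{i'}$ differ at it. The number of such vertices is hypergeometric with mean at least $\delta k/5$. Since $J\le\delta k/10$, the Chernoff bound shows that this number is at most $J$ with probability at most $e^{-\delta k/40}$. As $re^{-\delta k/40}=o(1)$, a fraction $1-o(1)$ of these clauses are private to $i$.

The number of clauses of $\Phi_1$ that are private to $i$ and have true set $A$ under $\sigma_i$ is therefore Poisson with mean at least
\[
 (1-o(1))\,\frac{an}{k^2}\cdot\frac{\binom{n-j}{k-j}}{\binom nk}
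 \ge(1-o(1))\,\frac{an}{k^2}\Big(\frac kn\Big)^{j},
\]
where we used $J^2/k=o(1)$. This is at least \eqref{eq:mean}. The counts are independent over all pairs $(i,A)$, because they involve disjoint families of clauses. By Lemma~\ref{lem:one}, each $\sigma_i$ is refuted by its private clauses with probability at least $1-e^{-3\delta^2n}$, and these $r$ events are independent.
\end{proof}

\subsection{Proof of Lemma \ref{lem:thin}}

Put $t:=\lceil\delta n\rceil$. A \emph{$t$-subcube} is the set of $2^t$ assignments obtained by fixing the values outside some $t$-subset of $V$. Call it \emph{heavy} if the fraction $\varphi$ of its elements that lie in $\Omega$ exceeds $e^{-2\delta^2n}$.

Fix a $t$-subcube and let $r:=\lfloor1/(32\delta)\rfloor$. The moment $\E{\varphi^r}$ is the probability that $r$ independent uniform elements of the subcube all lie in $\Omega$. Two such elements are at distance less than $t/4$ with probability at most $e^{-t/8}$. Lemma~\ref{lem:several} and Markov's inequality give
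\[
 \Prob{\text{the subcube is heavy}}\le e^{2r\delta^2n}\big(e^{-3r\delta^2n}+r^2e^{-\delta n/8}\big)\le2e^{-\delta n/40},
\]
since $1/40\le r\delta\le1/32$. By Markov's inequality again, with probability at least $1-2e^{-\delta n/80}$, at most a fraction $e^{-\delta n/80}$ of all $t$-subcubes are heavy.

Assume this event, and let $\Omega'\subseteq\Omega$ be nonempty. We claim that
\begin{equation}\label{eq:deficit}
 h_t(\Omega')/t\le\ln2-\delta/100.
\end{equation}
If $|\Omega'|\le2^ne^{-\delta n/100}$, this follows from $h_t/t\le h_n/n$. Otherwise, choose a uniform $t$-set $S$ and a uniform $\sigma\in\Omega'$. The subcube through $\sigma$ with free coordinates $S$ is heavy with probability at most
\[
 \frac{2^n}{|\Omega'|}\,e^{-\delta n/80}\le e^{-\delta n/400}\le\frac14.
\]
When it is not heavy, the $S$-fiber of $\Omega'$ through $\sigma$ has at most $2^te^{-2\delta^2n}$ elements. Hence $h_t(\Omega')\le t\ln2-\frac32\delta^2n\le t(\ln2-\delta)$, which proves \eqref{eq:deficit}.

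By Lemma~\ref{lem:han}, $h_k(\Omega')\le k\ln2-\delta k/100=\ln(1/\theta)$. So $\Omega$ is $\theta$-thin. \qed

\section{The Satisfiable Regime}\label{sec:sat}

It remains to prove Theorem~\ref{thm:random}(1). We follow the plan of \cite{AKS12}: satisfy the constraints around the high-degree vertices by a product state, and apply the local lemma to the rest. To keep the sharp constant, we enlarge the exceptional set until every remaining qubit is in at most one hyperedge that meets it.

Let $k$ be large in terms of $\eps$, and let $\Phi=\Phi(k,n,\alpha)$ with $\alpha\le(1-\eps)\alpha^*$. Put $\gamma:=2^{-13k}$, and let $B_0$ be the set of vertices of degree greater than $d^*-1$.

\begin{lemma}\label{lem:sparse}
With probability tending to one, $|B_0|\le2^{-19k}n$, and any $t$ hyperedges with $1\le t\le\gamma n$ cover more than $(k-5/4)t$ vertices.
\end{lemma}

\begin{proof}
Each degree is binomial with mean at most $(1-\eps)d^*$. By the Chernoff bound, it exceeds $d^*-1$ with probability at most $2^{-20k}$ for large $k$. Changing one hyperedge changes $|B_0|$ by at most $2k$, so the first claim follows from the bounded differences inequality.

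For the second, expose the $kt$ vertices of $t$ given hyperedges one at a time. Each repeats an earlier vertex with conditional probability at most $2kt/n$, and a failure needs at least $5t/4$ repeats. The probability of a failure at size $t$ is thus at most
\[
 \Big(\frac{e\alpha n}t\Big)^t\,2^{kt}\Big(\frac{2kt}n\Big)^{5t/4}\le\Big(8^k(t/n)^{1/4}\Big)^t.
\]
For $t\le\gamma n$ this is at most $2^{-kt/4}$, and it tends to zero for each fixed $t$. So its sum over $t$ tends to zero.
\end{proof}

\begin{lemma}\label{lem:core}
If the conclusions of Lemma~\ref{lem:sparse} hold, there is a set $B\supseteq B_0$ with $|B|\le2^{-18k}n$ such that
\begin{enumerate}
\item every hyperedge not contained in $B$ has at most one vertex in $B$;
\item every vertex outside $B$ lies in at most one hyperedge that meets $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $B_0\ne\varnothing$. Start with $B=B_0$ and repeat the following step while possible. If a hyperedge violates (1), add its vertices to $B$. Otherwise, if a vertex violates (2), add the vertices of two hyperedges that contain it and meet $B$. Each step uses $j\in\{1,2\}$ hyperedges not used before, and adds at most $(k-1)j-1$ vertices.

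Suppose that the process runs for $s=2|B_0|$ steps. These use $t\le2s\le\gamma n$ hyperedges, which cover at most
\[
 |B_0|+(k-1)t-s=(k-1)t-s/2\le(k-5/4)t
\]
vertices. This contradicts Lemma~\ref{lem:sparse}. So the process stops earlier, with $|B|\le5k|B_0|\le2^{-18k}n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}(1)]
Assume the conclusions of Lemma~\ref{lem:sparse}, take $B$ from Lemma~\ref{lem:core}, and fix arbitrary constraints on $\Phi$.

Fewer than $\gamma n$ hyperedges lie inside $B$, since $\lfloor\gamma n\rfloor$ hyperedges cover more than $|B|$ vertices. Any $t\ge1$ of them cover more than $kt/2$ vertices, so some vertex lies in exactly one of the $t$. We can therefore order the hyperedges inside $B$ so that each has a vertex contained in no earlier one. Process them in this order, assigning nonzero vectors of $\mathbb C^2$ to their unassigned qubits and leaving that new vertex for last. The constraint then becomes one linear equation on the last qubit, which has a nonzero solution. After assigning any remaining qubits of $B$ arbitrarily, we have a product state on $B$ that satisfies all constraints inside $B$.

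Substitute this state into the other constraints. Each one that meets $B$ becomes a form $f$ on $k-1$ qubits outside $B$. Introduce a new qubit for it, and replace $f$ by the two forms $f\otimes\langle0|$ and $f\otimes\langle1|$. This multiplies the dimensions of both the state space and the solution space by two.

There are now at most $2\alpha n$ constraints, each on $k$ qubits. Since $B\supseteq B_0$ and by Lemma~\ref{lem:core}(2), each qubit is in at most $d^*$ of them. Lemma~\ref{lem:qlll} gives, for large $k$,
\[
 Z(\Phi)\ge2^{n-|B|}\,(1-e2^{-k})^{2\alpha n}\ge2^ne^{-3n/k^2}.\qedhere
\]
\end{proof}

\end{document}
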